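\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{pf}{\noindent{\bf Proof:} }{\hfill Q.E.D.\par\medskip}

\def\PP{\mathcal{P}}
\def\FF{\mathcal{F}}
\def\Rb{\mathbf{R}}

\begin{document}
\baselineskip 16pt

\begin{center}
{\Large\bf Convolution symmetries, Toda $\tau$-functions and\\[4pt]
entrywise positivity in fixed dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{center}{\bf Abstract}\end{center}

\begin{small}
The P\'olya-Szeg\H{o} problem in fixed dimension asks which functions $f$, applied entry by entry, preserve positive semidefiniteness of $N\times N$ matrices. It is solved here for every $N$, for matrices with entries in an interval $(0,R)$, with no regularity assumed of $f$. The preservers are the continuous functions for which the $N\times N$ Hankel matrix of the derivatives $(x\,d/dx)^{i+j}f$ is positive semidefinite and $f^{(N-2)}$ is bounded near $0$. The leading minors of this matrix are Toda $\tau$-functions of hypergeometric type. The proof rests on the fact that the operator $x\,d/dx$ carries their positivity up to lattice site $N$ into positivity up to site $N-1$. For polynomials, the criterion reduces to the signs of $N$ coefficients and of one $\tau$-function of a single variable. For entries of both signs, the even and the odd preservers are determined in every dimension. For general functions on a symmetric interval, testing matrices of rank one, together with a Lipschitz condition at $0$, is shown to suffice for $N=3$ but not for $N=4$.
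\end{small}
\bigskip

\section{Introduction: entrywise positivity and $\tau$-functions}

The entrywise transformation
\begin{equation}
A=(a_{ij})\ \mapsto\ f[A]:=(f(a_{ij}))
\end{equation}
preserves positive semidefiniteness whenever $f$ is a power series with non-negative coefficients. P\'olya and Szeg\H{o} \cite{PS} deduced this from Schur's product theorem, and the theorems of Schoenberg, Rudin and Vasudeva \cite{Sch, Ru, V} show that no other function works for matrices of all sizes. When the size is fixed there are more solutions. For $E\subset\Rb$, let $\PP_N(E)$ be the set of real symmetric $N\times N$ matrices $A\succeq0$ with entries in $E$, and let
\begin{equation}
\FF_N(E):=\{f:E\to\Rb\ \mid\ f[A]\succeq0\ \text{ for all }A\in\PP_N(E)\}.
\end{equation}
The problem is to describe this cone. Its classical setting is
\begin{equation}
E=I:=(0,R),\qquad 0<R\le\infty .
\end{equation}

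For $N=2$ the answer is due to Vasudeva \cite{V}: $f$ must be non-negative and non-decreasing, with $f(\sqrt{xy})^2\le f(x)f(y)$. For general $N$, Horn \cite{Ho}, following Loewner, proved the necessary conditions
\begin{equation}
f\ge0,\quad f'\ge0,\quad\dots,\quad f^{(N-1)}\ge0 .
\label{LH}
\end{equation}
Conditions that are both necessary and sufficient have been found within special families. FitzGerald and Horn \cite{FH} determined the powers $x^\alpha$ in $\FF_N(I)$. Belton, Guillot, Khare and Putinar \cite{BGKP1} treated the polynomials $c_0+\dots+c_{N-1}x^{N-1}+c\,x^M$. Khare and Tao \cite{KT} extended this to sums of $N+1$ real powers, and found all sign patterns that the coefficients of a preserver can have. To our knowledge, no description of $\FF_N(I)$, or even of the polynomials in it, has been given for any $N\ge3$. The question is recorded as open in \cite{BGKP2, Kh}.

The problem is connected with the convolution symmetries of integrable hierarchies studied by Harnad and Orlov \cite{HO}. These are the operators that are diagonal on monomials,
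\begin{equation}
C_\rho:\ x^k\mapsto\rho_k\,x^k .
\label{conv}
\end{equation}
They form a commuting family, and they map $\tau$-functions to $\tau$-functions by rescaling the coefficients of Schur function expansions. In particular they act, through $f\mapsto C_\rho f$, on the 2KP-Toda $\tau$-functions of hypergeometric type \cite{OS}, which take the form
\begin{equation}
\tau_f(n,X,Y)=\frac{\det\big(f(x_iy_j)\big)_{1\le i,j\le n}}{\Delta(X)\Delta(Y)}
\label{taudet}
\end{equation}
when evaluated on two sets of $n$ eigenvalues. Here $\Delta$ is the Vandermonde determinant. For $X=Y$, the numerator is $\det f[A]$ for a matrix $A$ of rank one. When all the eigenvalues coincide, (\ref{taudet}) becomes, up to a positive factor,
\begin{equation}
\tau_n(f;x):=\det H_n(f;x),\qquad
H_n(f;x):=\big(D^{i+j}f(x)\big)_{0\le i,j\le n-1},\qquad D:=x\frac{d}{dx}.
\label{hankel}
\end{equation}

The main result ({\bf Proposition \ref{main}}) is that this most degenerate specialization decides the problem. For every $N\ge2$ and every function $f:I\to\Rb$,
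\begin{equation}
f\in\FF_N(I)\quad\Longleftrightarrow\quad
\begin{cases}
\ f\text{ is continuous},\\
\ H_N(f;x)\succeq0\ \text{ on } I,\\
\ f^{(N-2)}\text{ is bounded near }0,
\end{cases}
\label{criterion}
\end{equation}
with derivatives taken in the sense of distributions. Equivalently, the Loewner-Horn conditions (\ref{LH}) become sufficient once positivity on matrices of rank one is added to them. It also follows that the derivative of a preserver in dimension $N\ge3$ is a preserver in dimension $N-1$ ({\bf Corollary \ref{cor}}).

A first application is to polynomials and power series $f=\sum_kf_kx^k$. Such a function lies in $\FF_N(I)$ exactly when its first $N$ nonzero coefficients are positive and
\begin{equation}
\tau_N(f;x)=\sum_{k_1<\dots<k_N}f_{k_1}\cdots f_{k_N}\prod_{i<j}(k_j-k_i)^2\ x^{k_1+\dots+k_N}\ \ge\ 0
\quad\text{on } I
\end{equation}
({\bf Proposition \ref{series}}). The sharp thresholds of \cite{BGKP1, KT} on $I$ are the case of $N+1$ terms.

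A second application is to the symmetric interval $J:=(-R,R)$. For $N\ge3$ the criterion (\ref{criterion}) extends to all even and all odd functions ({\bf Proposition \ref{parity}}), which generalizes results on signed powers in \cite{BE, Hi, GKR1}. An arbitrary function lies in $\FF_3(J)$ if and only if it is Lipschitz near $0$ and preserves positivity on matrices of rank at most one ({\bf Proposition \ref{three}}). For $N=4$ the rank one test is insufficient on $J$, even for polynomials ({\bf Proposition \ref{four}}). We do not determine the full cone $\FF_N(J)$ for $N\ge4$.

Two classical tools enter the proof of (\ref{criterion}): a Wronskian test for total positivity \cite{Po, Ka}, and the integral formula of FitzGerald and Horn, which passes from $f'$ in dimension $N-1$ to $f$ in dimension $N$. What has been missing is a way to obtain the required positivity of $f'$ from that of $f$. This is supplied by the observation that $D$, itself a convolution operator with $\rho_k=k$, commutes with all the operators that define $H_N$ ({\bf Lemma \ref{descent}}). The classical material is reviewed first.

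\section{Determinantal $\tau$-functions and positivity}

This section collects known results. Short proofs are included for those on which the classification depends.

\subsection{Schur function expansions and the Toda chain}

For a convergent power series $f=\sum_{k\ge0}f_kx^k$, the Cauchy-Binet identity gives
\begin{equation}
\tau_f(n,X,Y)=\sum_{\ell(\lambda)\le n}r_\lambda(n)\,s_\lambda(X)s_\lambda(Y),\qquad
r_\lambda(n):=\prod_{i=1}^nf_{\lambda_i-i+n},
\label{schur}
\end{equation}
where $s_\lambda$ is the Schur function of the partition $\lambda$. The convolution (\ref{conv}) multiplies $r_\lambda(n)$ by $\prod_i\rho_{\lambda_i-i+n}$ (see \cite[Section 3.3]{HO}). The expansion (\ref{schur}) was brought to bear on entrywise positivity in \cite{BGKP1, KT}.

The confluent version holds for any finite sum of real powers, or convergent power series, $f=\sum_jc_jx^{\alpha_j}$. Since $Dx^\alpha=\alpha x^\alpha$,
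\begin{equation}
H_n(f;x)=\sum_jc_jx^{\alpha_j}\,v_jv_j^T,\qquad v_j:=(1,\alpha_j,\dots,\alpha_j^{n-1})^T,
\label{gram}
\end{equation}
and hence
\begin{equation}
\tau_n(f;x)=\sum_{j_1<\dots<j_n}c_{j_1}\cdots c_{j_n}\,
\Delta(\alpha_{j_1},\dots,\alpha_{j_n})^2\,x^{\alpha_{j_1}+\dots+\alpha_{j_n}} .
\label{tauexp}
\end{equation}
For a power series, Weyl's dimension formula identifies this with (\ref{schur}) at $x_i=y_i=\sqrt x$, multiplied by $x^{n(n-1)/2}\prod_{j<n}(j!)^2$.

For any smooth $f$, the Desnanot-Jacobi identity applied to $H_{n+1}$ is the bilinear equation of the Toda chain,
\begin{equation}
\tau_n\,D^2\tau_n-(D\tau_n)^2=\tau_{n+1}\tau_{n-1},\qquad \tau_0:=1 .
\label{toda}
\end{equation}
The quadratic form of $H_N(f;x)$, evaluated on the coefficient vector of a polynomial $P$, equals $P(D)^2f(x)$. Thus $H_N(f)\succeq0$ on $I$ means that
\begin{equation}
P(D)^2f\ge0\quad\text{on $I$, for every real polynomial $P$ with }\deg P\le N-1 .
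\label{pos}
\end{equation}
If $f$ is merely continuous, we take (\ref{pos}), read as an inequality between distributions, as the definition of $H_N(f)\succeq0$.

\subsection{Matrices of rank one}

The next two lemmas go back to P\'olya \cite{Po} and Karlin \cite[Chapter 2]{Ka}.

\begin{lemma}
\label{polya}
Let $\phi_1,\dots,\phi_n$ be smooth functions on an interval, whose Wronskians $W(\phi_1,\dots,\phi_k)$, $1\le k\le n$, are everywhere positive. Then $\det(\phi_j(s_i))_{1\le i,j\le n}>0$ whenever $s_1<\dots<s_n$.
\end{lemma}
\begin{pf}
The case $n=1$ is trivial. For $n>1$ put $\chi_j:=(\phi_{j+1}/\phi_1)'$. Then
\[
W(\chi_1,\dots,\chi_{k-1})=\phi_1^{-k}\,W(\phi_1,\dots,\phi_k)>0 .
\]
Dividing the $i$th row by $\phi_1(s_i)$ and subtracting consecutive rows gives
\[
\det(\phi_j(s_i))=\prod_{i=1}^n\phi_1(s_i)\int_{s_1}^{s_2}\!dt_1\cdots\int_{s_{n-1}}^{s_n}\!dt_{n-1}\,
\det(\chi_j(t_i))_{1\le i,j\le n-1},
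\]
which is positive by induction.
\end{pf}

\begin{lemma}
\label{rankone}
For $f\in C^\infty(I)$ the following are equivalent.
\begin{enumerate}
\item[\rm(i)] $f[A]\succeq0$ for all $A\in\PP_N(I)$ of rank one.
\item[\rm(ii)] $f[A]\succeq0$ for all $A\in\PP_N(I)$ of the form $(x\,w^{i+j})_{0\le i,j\le N-1}$.
\item[\rm(iii)] $H_N(f)\succeq0$ on $I$.
\end{enumerate}
\end{lemma}
\begin{pf}
Put $g(t):=f(e^t)$, so that $D$ becomes $d/dt$. Clearly (i) implies (ii).

Assume (ii), and let $\deg P\le N-1$. Let $U$ be the shift $t\mapsto t+\epsilon$, and write $P((U-1)/\epsilon)=\sum_{i=0}^{N-1}c_iU^i$. For small $\epsilon>0$,
\[
P\Big(\frac{U-1}{\epsilon}\Big)^2g(t)=\sum_{i,j}c_ic_j\,g(t+(i+j)\epsilon)\ge0 .
\]
Letting $\epsilon\to0$ gives (iii).

Assume (iii). By (\ref{gram}), adding $\epsilon(1+x+\dots+x^{N-1})$ to $f$ makes $H_N$ positive definite. Since (i) survives the limit $\epsilon\to0$, we may suppose that $\tau_1,\dots,\tau_N>0$ on $I$. Let $s_1<\dots<s_N$ and $t$ be smaller than $\frac12\log R$. The first $k$ of the functions $s\mapsto g^{(j-1)}(s+t)$, $j=1,\dots,N$, have Wronskian $\tau_k(f;e^{s+t})$. So Lemma \ref{polya} gives
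\[
\det\big(g^{(j-1)}(s_i+t)\big)_{1\le i,j\le k}>0,\qquad 1\le k\le N .
\]
These determinants are the Wronskians of the functions $t\mapsto g(s_i+t)$. A second application of Lemma \ref{polya} shows that all leading principal minors of $(g(s_i+s_j))$ are positive. This proves (i) for $A=uu^T$ with distinct $u_i=e^{s_i}$, and the remaining cases follow by continuity.
\end{pf}

\subsection{The FitzGerald-Horn formula}

Let $E$ be $I$ or $J$, and let $A\in\PP_N(E)$. Define
\begin{equation}
Z:=\Big(\frac{a_{iN}a_{jN}}{a_{NN}}\Big)_{1\le i,j\le N},\qquad B:=A-Z,\qquad A_t:=Z+tB\quad(0\le t\le1),
\label{ZB}
\end{equation}
with $Z:=0$ if $a_{NN}=0$. The last row and column of $B$ vanish, and $B\succeq0$ because its remaining block is a Schur complement. In particular $z_{ii}\le a_{ii}$. Hence $Z\in\PP_N(E)$, and by convexity $A_t\in\PP_N(E)$. Write $\hat A_t$ for the upper left $(N-1)\times(N-1)$ block of $A_t$. The following argument was used for powers in \cite{FH}, and stated as a general extension principle in \cite{KT}.

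\begin{lemma}
\label{extension}
Let $f$ be locally Lipschitz on $E$. If $f[Z]\succeq0$, and $f'[\hat A_t]$ is defined and positive semidefinite for almost all $t$, then $f[A]\succeq0$.
\end{lemma}
\begin{pf}
With $\circ$ denoting the entrywise product,
\begin{equation}
f[A]-f[Z]=\int_0^1B\circ f'[A_t]\,dt .
\label{FH}
\end{equation}
Only the block $\hat A_t$ contributes, and the integrand is positive semidefinite by Schur's product theorem.
\end{pf}

\section{Convolution symmetries and the classification}

\subsection{Convolution action on functions of a positive variable}

For $\rho\in C_c^\infty(0,1)$ and a continuous function $f$ on $I$, put
\begin{equation}
C_\rho f(x):=\int_0^1\rho(s)f(sx)\,\frac{ds}{s}=\int_0^R\rho(y/x)f(y)\,\frac{dy}{y}.
\label{Crho}
\end{equation}
This is the operator (\ref{conv}) with $\rho_k=\int\rho(s)s^{k-1}ds$. The second expression shows that $C_\rho f$ is smooth on $I$, and extends the definition to distributions. Differentiation and integration by parts give
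\begin{equation}
DC_\rho f=C_\rho Df=C_{-D\rho}f,\qquad (C_\rho f)^{(k)}=C_{s^k\rho}\,f^{(k)} .
\label{commute}
\end{equation}

We call $\rho$ a {\it mollifier} if $\rho\ge0$ and $\rho_0=1$. As the support of a mollifier shrinks to the point $1$, $C_\rho f\to f$ locally uniformly. Moreover
\begin{equation}
(C_\rho f)[A]=\int_0^1\rho(s)\,f[sA]\,\frac{ds}{s}.
\label{average}
\end{equation}
So if $f$ preserves positivity on a set of matrices that is stable under $A\mapsto sA$, $0<s<1$, then $C_\rho f$ does too. Smoothing was already used by Horn \cite{Ho}. The advantage of the multiplicative version is that it also respects the conditions in (\ref{criterion}).

\begin{lemma}
\label{smoothing}
Let $N\ge2$, and let $f$ be continuous on $I$ with $H_N(f)\succeq0$. Suppose that the distribution $f^{(N-2)}$ is a bounded function on some interval $(0,\delta)$. Then, for every mollifier $\rho$, the smooth function $F=C_\rho f$ satisfies $H_N(F)\succeq0$, and
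\begin{equation}
D^jF^{(k)}\ \text{ is bounded near $0$ for all }\ j\ge0,\ \ 0\le k\le N-2 .
\label{tame}
\end{equation}
\end{lemma}
\begin{pf}
By (\ref{commute}), $P(D)^2F=C_\rho(P(D)^2f)$. At each point this is the value of a non-negative distribution on a non-negative test function. By integration, all $f^{(k)}$ with $k\le N-2$ are bounded near $0$. By (\ref{commute}) again, $D^jF^{(k)}=C_{\tilde\rho}f^{(k)}$ with $\tilde\rho=(-D)^j(s^k\rho)\in C_c^\infty(0,1)$, which gives (\ref{tame}).
\end{pf}

\subsection{Convolution action on the Toda chain}

The convolution operator $D$ multiplies the coefficient $r_\lambda(n)$ in (\ref{schur}) by $\prod_i(\lambda_i-i+n)$. The coefficients may have either sign, so the effect on positivity cannot be read off from the expansion. It is, however, transparent in the form (\ref{pos}).

\begin{lemma}
\label{descent}
Let $N\ge2$ and $F\in C^\infty(I)$. Suppose that $H_N(F)\succeq0$ on $I$ and that each $D^jF$ is bounded near $0$. Then
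\begin{equation}
H_{N-1}(DF)\succeq0\qquad\text{and}\qquad H_{N-1}(F')\succeq0\qquad\text{on } I .
\end{equation}
\end{lemma}
\begin{pf}
Let $\deg P\le N-2$ and $G:=P(D)^2F$. The operator $DP(D)$ has degree at most $N-1$ in $D$, so
\begin{equation}
D^2G=\big(DP(D)\big)^2F\ge0 .
\end{equation}
Thus $G(e^t)$ is convex on the half-line $t<\log R$, and it is bounded as $t\to-\infty$. If its slope were negative at some point, it would tend to $+\infty$ in that direction. Hence
\begin{equation}
P(D)^2DF=DG\ge0,
\end{equation}
which is the first assertion. For the second, $DF=xF'$ and $D(x\phi)=x(D+1)\phi$ give
\[
P(D)^2DF=x\,P(D+1)^2F' ,
\]
and every real polynomial of degree at most $N-2$ is of the form $P(\,\cdot\,+1)$.
\end{pf}

Lemma \ref{descent} lowers the dimension by one, and Lemma \ref{extension} raises it by one. Together they give an induction.

\begin{proposition}
\label{smoothcase}
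Let $N\ge1$, and let $F\in C^\infty(I)$ satisfy $H_N(F)\succeq0$ and {\rm(\ref{tame})}. Then $F\in\FF_N(I)$. If $N\ge2$, then also $F'\in\FF_{N-1}(I)$.
\end{proposition}
\begin{pf}
For $N=1$, both the hypothesis and the conclusion say that $F\ge0$. Let $N\ge2$. By Lemma \ref{descent}, $H_{N-1}(F')\succeq0$. Also $F'$ satisfies (\ref{tame}) with $N-1$ in place of $N$. By induction, $F'\in\FF_{N-1}(I)$. For $A\in\PP_N(I)$ we then have $F'[\hat A_t]\succeq0$ for all $t$, while $F[Z]\succeq0$ by Lemma \ref{rankone}. Lemma \ref{extension} gives $F[A]\succeq0$.
\end{pf}

\subsection{Positivity preservers in dimension $N$}

We can now prove the main result.

\begin{proposition}
\label{main}
Let $N\ge2$, $0<R\le\infty$ and $I=(0,R)$. For an arbitrary function $f:I\to\Rb$ the following are equivalent, derivatives being taken in the sense of distributions.
\begin{enumerate}
\item[\rm(a)] $f[A]\succeq0$ for all $A\in\PP_N(I)$.
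\item[\rm(b)] $f[A]\succeq0$ for all $A\in\PP_N(I)$ of the form $(a+b\,w^{i+j})_{0\le i,j\le N-1}$, with $a,b\ge0$ and $w\in\Rb$.
\item[\rm(c)] $f$ is continuous, $H_N(f)\succeq0$ on $I$, and $f^{(k)}\ge0$ for $0\le k\le N-1$.
\item[\rm(d)] $f$ is continuous, $H_N(f)\succeq0$ on $I$, and $f^{(N-2)}$ is bounded near $0$.
\end{enumerate}
\end{proposition}
\begin{pf}
The implication (a) $\Rightarrow$ (b) is trivial.

(b) $\Rightarrow$ (c). We follow the argument of Loewner and Horn \cite{Ho}, with Hankel test matrices as in \cite{BGKP3}. Consider first the upper left $2\times2$ block of $f[A]$. The choice $a=0$, $0<w\le1$ shows that $f\ge0$ and
\[
f(\sqrt{xy})\le\sqrt{f(x)f(y)}\le\tfrac12\big(f(x)+f(y)\big).
\]
The choice $w=-1$ gives $f(a-b)\le f(a+b)$. So $f(e^t)$ is monotone and midpoint convex, and therefore continuous.

By (\ref{average}), $F=C_\rho f$ satisfies (b) for every mollifier $\rho$. Lemma \ref{rankone} gives $H_N(F)\succeq0$. Let $k\le N-1$ and $u_i:=2^i$, $0\le i\le N-1$. Choose $c_i$ such that $\sum_ic_iu_i^l$ is $0$ for $l<k$ and $1$ for $l=k$. For $a\in I$ and $b\to0^+$, Taylor's formula gives
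\[
0\le\sum_{i,j}c_ic_jF(a+b\,u_iu_j)=\frac{F^{(k)}(a)}{k!}\,b^k+O(b^{k+1}),
\]
so that $F^{(k)}\ge0$. All these inequalities pass to the limit $F\to f$ in the sense of distributions.

(c) $\Rightarrow$ (d). Since $f^{(N-1)}\ge0$, the distribution $f^{(N-2)}$ is a non-decreasing function. It is non-negative, and hence bounded near $0$.

(d) $\Rightarrow$ (a). By Lemma \ref{smoothing} and Proposition \ref{smoothcase}, $C_\rho f\in\FF_N(I)$ for every mollifier $\rho$. The cone $\FF_N(I)$ is closed under pointwise limits.
\end{pf}

\begin{corollary}
\label{cor}
{\rm(i)} Let $N\ge2$, and let $f$ be continuous on $I$, with $f^{(N-2)}$ bounded near $0$. If $f[A]\succeq0$ for all $A\in\PP_N(I)$ of rank one, then $f\in\FF_N(I)$.

{\rm(ii)} If $N\ge3$ and $f\in\FF_N(I)$, then $f\in C^{2N-4}(I)$ and $f'\in\FF_{N-1}(I)$.
\end{corollary}
\begin{pf}
(i) By (\ref{average}) and Lemma \ref{rankone}, $H_N(C_\rho f)\succeq0$ for every mollifier. Hence $H_N(f)\succeq0$, and (d) holds.

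(ii) Let $g(t)=f(e^t)$. Taking $P(D)=D^{N-1}$ in (\ref{pos}) gives $g^{(2N-2)}\ge0$. So $g^{(2N-4)}$ is convex, and in particular continuous. Then $f'$ is the pointwise limit of the functions $(C_\rho f)'$, which lie in $\FF_{N-1}(I)$ by Lemma \ref{smoothing} and Proposition \ref{smoothcase}.
\end{pf}

\begin{example}{\rm\small
For $f=x^\alpha$ we have $P(D)^2f=P(\alpha)^2f\ge0$, so only the condition at the origin matters. It holds exactly when $\alpha$ is a non-negative integer or $\alpha\ge N-2$. This is the theorem of \cite{FH}.}
\end{example}

\begin{example}{\rm\small
In the first new case, $N=3$, a function $f\in C^4(I)$ is a preserver if and only if $f'$ is bounded near $0$ and
\begin{equation}
\begin{pmatrix} f&Df&D^2f\\ Df&D^2f&D^3f\\ D^2f&D^3f&D^4f\end{pmatrix}\succeq0\quad\text{on } I .
\end{equation}}
\end{example}

\begin{remark}{\rm\small
Zero entries add only one condition. For $N\ge3$, a function lies in $\FF_N([0,R))$ if and only if its restriction lies in $\FF_N(I)$ and $f(0)=f(0^+)$. For sufficiency, add $\epsilon$ to every entry of $A$ and let $\epsilon\to0$. For necessity, note that $\FF_N\subset\FF_3$, by repeating rows and columns. Apply $f$ to $\epsilon$ times the Gram matrix of the vectors $(1,0)$, $(0,1)$, $(1,1)$. As $\epsilon\to0$, the values of the resulting quadratic form at $(1,1,-2)$ and $(1,-1,0)$ tend to $\pm2(f(0)-f(0^+))$.}
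\end{remark}

\section{Applications to power series and to signed entries}

We first reduce the matrix inequality in Proposition \ref{main} to a scalar one for series, and then turn to the interval $J=(-R,R)$.

\subsection{Power series and a single $\tau$-function}

Let $f$ be either a finite sum of real powers, or a function that is real analytic on $[0,R)$. List the nonzero terms of its expansion at the origin as
\begin{equation}
f=\sum_{j\ge0}c_jx^{\alpha_j},\qquad \alpha_0<\alpha_1<\cdots,\qquad c_j\ne0 .
\end{equation}

\begin{proposition}
\label{series}
For $N\ge2$, such a function lies in $\FF_N(I)$ if and only if
\begin{enumerate}
\item[\rm(1)] each $\alpha_j$ is a non-negative integer or is at least $N-2$;
\item[\rm(2)] each $c_j$ with $j\le N-1$ is positive;
\item[\rm(3)] $\tau_N(f;x)\ge0$ for all $x\in I$.
\end{enumerate}
\end{proposition}
\begin{pf}
Condition (1) says precisely that $f^{(N-2)}$ is bounded near $0$. Assuming it, we must show that $H_N(f)\succeq0$ is equivalent to (2) and (3). If $f$ has at least $n$ terms, (\ref{tauexp}) gives
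\begin{equation}
\tau_n(f;x)\sim c_0\cdots c_{n-1}\,\Delta(\alpha_0,\dots,\alpha_{n-1})^2\,x^{\alpha_0+\dots+\alpha_{n-1}},
\qquad x\to0^+ .
\label{leading}
\end{equation}
So $H_N(f)\succeq0$ implies (2) and (3).

Conversely, assume (2) and (3). If $f$ has at most $N$ terms, then $H_N(f)\succeq0$ by (\ref{gram}). Otherwise $\tau_1,\dots,\tau_{N-1}$ are positive and bounded near $0$, by (\ref{leading}). Suppose that their product has a zero in $I$, and let $x_0$ be the first one. On $(0,x_0)$, the Toda equation (\ref{toda}) and (3) give
\[
D^2\log\tau_n=\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2}\ge0,\qquad 1\le n\le N-1 .
\]
Each $\log\tau_n(f;e^t)$ is therefore convex for $t<\log x_0$. Being bounded above as $t\to-\infty$, it is non-decreasing. Hence $\tau_n(f;x_0)>0$ for all $n\le N-1$, a contradiction. Thus $H_{N-1}(f;x)$ is positive definite throughout $I$, and its Schur complement in $H_N(f;x)$ is $\tau_N/\tau_{N-1}\ge0$.
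\end{pf}

The necessity of (2) was known \cite{GKR2, KT}. For a polynomial, (1) is automatic, and (3) concerns one explicit polynomial in one variable, so it can be decided by Sturm's theorem.

\begin{example}{\rm\small
Let $R<\infty$ and $f=\sum_{j=0}^{N-1}c_jx^{\alpha_j}-t\,x^M$, where $c_j>0$, $M>\alpha_{N-1}$, and the exponents satisfy (1). By (\ref{tauexp}), $\tau_N$ is a positive multiple of
\begin{equation}
1-t\sum_{j=0}^{N-1}\frac{x^{M-\alpha_j}}{c_j}\prod_{i\ne j}\Big(\frac{M-\alpha_i}{\alpha_j-\alpha_i}\Big)^2 .
\end{equation}
So $f\in\FF_N(I)$ if and only if this expression is non-negative at $x=R$. This is the threshold of \cite{BGKP1, KT}.}
\end{example}

\begin{example}{\rm\small
Let $N=3$, $R=\infty$ and $f=1+x+x^2-t\,x^3+x^4+x^5+x^6$. With $e_k:=x^k+x^{-k}$, eq.~(\ref{tauexp}) gives $\tau_3=x^9(Q_0-t\,Q_1)$, where
\begin{align}
Q_0&=4e_6+144e_4+656e_3+1836e_2+2448e_1+800,\\
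Q_1&=36e_5+36e_4+4e_3+144e_2+936e_1+3176 .
\end{align}
Hence $f$ preserves positivity of all $3\times3$ matrices with positive entries if and only if $t\le\min_{x>0}Q_0/Q_1$. Numerically, this minimum is about $1.56$.}
\end{example}

\subsection{Even and odd functions}

On $J$, the condition at the origin becomes two-sided.

\begin{lemma}
\label{origin}
If $N\ge3$ and $f\in\FF_N(J)$, then in a neighbourhood of $0$ the function $f$ is Lipschitz and the distribution $f^{(N-2)}$ is bounded.
\end{lemma}
\begin{pf}
Fix $a>0$ with $2a^2<R$. Let $t_1,\dots,t_{N-1}\in[-a/2,a/2]$ be distinct, and put $c_i:=\prod_{j\ne i}(t_i-t_j)^{-1}$. Let $A\in\PP_N(J)$ be the Gram matrix of the $N-1$ vectors $(a,t_i)$ and the vector $(0,a)$. The Cauchy-Schwarz inequality for $f[A]$ gives
\begin{equation}
\Big(\sum_ic_if(at_i)\Big)^2\le f(a^2)\sum_{i,j}c_ic_jf(a^2+t_it_j).
\end{equation}
The sum on the right is a divided difference of $f(a^2+tt')$, of order $N-2$ in each of $t$ and $t'$. It is bounded independently of the nodes, because $f\in C^{2N-4}(I)$ by Corollary \ref{cor}. So the divided differences of $f$ of order $N-2$ are bounded on $[-a^2/2,a^2/2]$. Those of lower order are then bounded too, as one sees by changing one node at a time. In particular $f$ is Lipschitz there. Finally, $f^{(N-2)}$ is a distributional limit of uniformly bounded difference quotients.
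\end{pf}

\begin{proposition}
\label{parity}
Let $N\ge3$, and let $f:J\to\Rb$ be even or odd. Then $f\in\FF_N(J)$ if and only if $f$ is continuous, $H_N(f)\succeq0$ on $I$, and the distribution $f^{(N-2)}$ is bounded in a neighbourhood of $0$ in $J$.
\end{proposition}
\begin{pf}
Necessity follows from Proposition \ref{main} and Lemma \ref{origin}.

For sufficiency, let $\rho$ be a mollifier, and define $F=C_\rho f$ on $J$ by the first integral in (\ref{Crho}). Then $F$ has the parity of $f$ and is smooth away from $0$, and the distribution $F^{(N-2)}$ is locally bounded on $J$. Thus $F^{(k)}$ is locally Lipschitz on $J$ for $k\le N-3$. By Proposition \ref{main} and Corollary \ref{cor}, the restriction of $F^{(k)}$ to $I$ lies in $\FF_{N-k}(I)$ for $k\le N-2$.

We claim that $F^{(k)}[A]\succeq0$ for every $A\in\PP_{N-k}(J)$ with no zero entry. Suppose first that $A=\Sigma A^+\Sigma$, where $A^+$ has positive entries and $\Sigma$ is a diagonal matrix of signs. Then $F^{(k)}[A]$ equals $F^{(k)}[A^+]$ or $\Sigma F^{(k)}[A^+]\Sigma$, according to the parity of $F^{(k)}$, and the claim holds. This covers all $A$ of rank one. It also covers all $2\times2$ matrices, and hence the case $k=N-2$.

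For smaller $k$ we use descending induction. The matrix $Z$ of (\ref{ZB}) has rank one and no zero entry, and $A_t$ has a zero entry for only finitely many $t$. So Lemma \ref{extension} applies to $F^{(k)}$, and the claim follows.

Matrices with no zero entry are dense in $\PP_N(J)$, so $F\in\FF_N(J)$. Now let $F\to f$.
\end{pf}

For instance, with $\alpha>0$, the function $|x|^\alpha$ is a preserver exactly when $\alpha$ is an even integer or $\alpha\ge N-2$. The same holds for $\mathrm{sgn}(x)|x|^\alpha$ with odd integers in place of even ones (cf.\ \cite{BE, Hi, GKR1}).

\subsection{Arbitrary functions in dimensions three and four}

In dimension three, the assumption of parity can be dropped.

\begin{proposition}
\label{three}
A function $f:J\to\Rb$ lies in $\FF_3(J)$ if and only if it is Lipschitz near $0$ and $f[A]\succeq0$ for all $A\in\PP_3(J)$ of rank at most one.
\end{proposition}
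\begin{pf}
Necessity follows from Lemma \ref{origin}.

Conversely, the two conditions imply that $f(e^t)$ is midpoint convex and bounded on an interval, hence continuous. By Corollary \ref{cor}, $f$ restricts to an element of $\FF_3(I)$, and $f'\in\FF_2(I)$. Being non-negative and non-decreasing, $f'$ extends continuously to an element $\phi$ of $\FF_2([0,R))$. Define the odd $C^1$ function
\[
\tilde f(x):=\int_0^x\phi(|y|)\,dy,\qquad x\in J ,
\]
which equals $f(x)-f(0)$ for $x\ge0$. Take $u=(0,\sqrt x,-\sqrt x)^T$, and evaluate the quadratic form of $f[uu^T]$ at $(0,1,-1)$ and $(-2,1,1)$. This gives $|f(-x)-f(0)|\le\tilde f(x)$ for $x\in I$. Consequently
\begin{equation}
|f(y)-f(z)|\le|\tilde f(y)-\tilde f(z)|\qquad\text{for all }y\in J,\ z\in[0,R).
\label{dominate}
\end{equation}

Let $A\in\PP_3(J)$. Two of its three off-diagonal entries have a non-negative product, so after relabelling we may assume that $a_{13}a_{23}\ge0$. Then $z_{12}\ge0$ in (\ref{ZB}). The matrices
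\[
M:=f[A]-f[Z],\qquad \tilde M:=\tilde f[A]-\tilde f[Z]
\]
vanish outside their upper left $2\times2$ blocks. Taking absolute values of the entries preserves positivity of $2\times2$ matrices, so $\tilde f'[\hat A_t]\succeq0$, and (\ref{FH}) gives $\tilde M\succeq0$. Now $M$ and $\tilde M$ have the same diagonal, and $|M_{12}|\le|\tilde M_{12}|$ by (\ref{dominate}). Hence $M\succeq0$, and $f[A]=f[Z]+M\succeq0$.
\end{pf}

The corresponding statement in dimension four is false.

\begin{proposition}
\label{four}
There is a real polynomial $p$ such that $p[A]\succeq0$ for all $A\in\PP_4((-1,1))$ of rank at most one, but not for all those of rank two.
\end{proposition}
\begin{pf}
We construct a $C^6$ example, whose second derivative has a narrow peak at a negative point, and then approximate it.

\smallskip\noindent
{\it Step 1: the function.} For an integer $k\ge2$ put $\nu:=7+36k$ and
\begin{equation}
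F(x):=x^7+x^{43}+\nu^{-7/2}x^\nu,\qquad
S:=\frac{\tau_2(F)}{\tau_1(F)},\qquad T:=\frac{\tau_3(F)}{\tau_2(F)} .
\end{equation}
Let $k\to\infty$. The values $D^jF(1)$ with $j\le3$ tend to those for $x^7+x^{43}$, for which $DF=50$, $S=648$ and $DS=25S$ at $x=1$. On the other hand $D^4F(1)\to\infty$, and hence $T(1)\to\infty$. Since $2\cdot648>50\cdot25$, we can fix $k$ so that
\begin{equation}
2S^2>DF\cdot DS\quad\text{and}\quad TF>S^2\qquad\text{at }x=1 .
\label{choice}
\end{equation}
For $\sigma=e^{-\eta}$, with $\eta>0$ small, define
\begin{align}
\kappa_1&:=\min_{uv=\sigma,\ 0<u,v\le1}\sqrt{S(u^2)S(v^2)}=S(1)-\eta\,DS(1)+O(\eta^2),\\
\kappa_2&:=\Big(\frac1{S(1)}+\frac{\sigma^{-2}-1}{DF(1)}\Big)^{-1}=S(1)-\eta\,\frac{2S(1)^2}{DF(1)}+O(\eta^2).
\end{align}
By (\ref{choice}) we can fix $\eta$ so that $\kappa_2<\kappa_1$, and so that $T(u^2)F(v^2)>\kappa_1^2$ for all $u,v\in[\sigma,1]$. Fix $\kappa\in(\kappa_2,\kappa_1)$, and $\psi\in C_c^\infty(\Rb)$ with $\max|\psi''|=\psi''(0)=1$. Define $f_\epsilon\in C^6[-1,1]$ by $f_\epsilon(0):=0$ and
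\begin{equation}
f_\epsilon(x):=F(x),\qquad
f_\epsilon(-x):=h_\epsilon(x):=\kappa\,\epsilon^2\psi\big(\epsilon^{-1}\log(x/\sigma)\big),\qquad 0<x\le1 .
\end{equation}
As $\epsilon\to0$, the support of $h_\epsilon$ shrinks to $\sigma$ and $h_\epsilon\to0$ in $C^1$, while $|D^2h_\epsilon|\le\kappa=D^2h_\epsilon(\sigma)$.

\smallskip\noindent
{\it Step 2: rank two.} For $\sigma<r<1$ put
\[
\mu(r):=\frac{\sigma^2}{S(r)}+\frac{r^2-\sigma^2}{DF(r)} .
\]
As $r\to1$, $\kappa\mu(r)/\sigma^2\to\kappa/\kappa_2>1$. Fix $r$ with $\kappa\mu(r)>\sigma^2$, and choose $\xi,\xi'\in\Rb^2$ with $|\xi|^2=|\xi'|^2=r$ and $\xi\cdot\xi'=-\sigma$. Let $K$ be the kernel on the open unit disc obtained by applying $f_\epsilon$ to the scalar product. For $e\in\Rb^2$, consider the functional
\[
L\chi:=\partial_e\chi(\xi)-(e\cdot\xi)\frac{F'(r)}{F(r)}\,\chi(\xi).
\]
If $e_1$ and $e_2$ are the components of $e$ parallel and orthogonal to $\xi$, then
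\[
(L\otimes L)K=\big(S(r)\,e_1^2+DF(r)\,e_2^2\big)/r .
\]
Choose $e$ to maximize $e\cdot\xi'$ subject to $(L\otimes L)K=1$. The maximum is $\sqrt{\mu(r)}$. Define $L'$ and $e'$ in the same way, with $\xi$ and $\xi'$ interchanged. As $\epsilon\to0$,
\[
(L\otimes L')K=f_\epsilon''(-\sigma)\,(e\cdot\xi')(e'\cdot\xi)+o(1)\ \longrightarrow\ \kappa\mu(r)/\sigma^2>1 .
\]
So for small $\epsilon$ the quadratic form of $K$ is negative on $L-L'$. This functional is a limit of combinations of four point evaluations. Hence $f_\epsilon[A]$ has a negative eigenvalue for some $A\in\PP_4((-1,1))$ of rank at most two.

\smallskip\noindent
{\it Step 3: rank one.} Put $\Phi(u):=(u^7,u^{43},\nu^{-7/4}u^\nu)$, so that $F(uv)=\Phi(u)\cdot\Phi(v)$. For a matrix $(u_iu_j)$, separate the positive from the negative $u_i$. Those equal to zero contribute nothing. The quadratic form of $(f_\epsilon(u_iu_j))$ becomes
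\[
|L\Phi|^2+|L'\Phi|^2+2\,(L\otimes L')\,h_\epsilon(uv),
\]
where now $L$ and $L'$ are combinations of evaluations at $m$ and $m'$ distinct nodes in $(0,1)$, with $m+m'\le4$. It suffices to prove that, for all small $\epsilon$ and all such $L$, $L'$,
\begin{equation}
|(L\otimes L')\,h_\epsilon(uv)|\le|L\Phi|\,|L'\Phi| .
\label{cross}
\end{equation}

Suppose that this fails along a sequence $\epsilon\to0$. We may take $m$ and $m'$ fixed. Then $1\le m,m'\le3$, and each functional has a node that is at least $\sigma/2$. Using divided differences in the variable $z=u^{36}$, write
\[
L\chi=\sum_{j=0}^{m-1}\gamma_j\,[z_0,\dots,z_j]\,(u^{-7}\chi),
\]
and similarly for $L'$. The divided differences of $u^{-7}\Phi=(1,z,\nu^{-7/4}z^k)$ of orders $0,1,2$ are bounded vectors of the form $(1,*,*)$, $(0,1,*)$, $(0,0,d)$, with $d\ge\nu^{-7/4}\max_iz_i^{k-2}$. Hence $L\Phi\ne0$, and after normalizing $|L\Phi|=|L'\Phi|=1$, the coefficients $\gamma_j$, $\gamma_j'$ are bounded. Pass to a subsequence along which they and the nodes converge.

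The left side of (\ref{cross}) is a bounded combination of divided differences, of total order at most $m+m'-2\le2$, of the function $(uv)^{-7}h_\epsilon(uv)$ of $(z,z')\in[0,1]^2$. This function tends to $0$ in $C^1$. So the terms of total order at most one tend to $0$. There is a term of total order two only if $m+m'=4$. If two nodes of the same functional have different limits, this term is a difference quotient of divided differences of total order one, and it too tends to $0$.

Since the left side of (\ref{cross}) exceeds $1$, it follows that $m+m'=4$, that all nodes of $L$ tend to one point $u$ and all nodes of $L'$ to one point $v$, and that $uv=\sigma$. The limits of $L$ and $L'$ are then differential operators evaluated at $u$ and $v$, with leading terms $\gamma D^{m-1}$ and $\gamma'D^{m'-1}$, say. Up to factorials, a divided difference is an average of the corresponding derivative. Therefore
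\[
1\le\limsup|(L\otimes L')\,h_\epsilon(uv)|\le|\gamma\gamma'|\,\kappa .
\]
The Gram matrix of $\Phi,D\Phi,D^2\Phi$ at $u$ is $H_3(F;u^2)$, so the normalization gives
\[
\gamma^2\,\frac{\tau_m(F;u^2)}{\tau_{m-1}(F;u^2)}\le1,\qquad
\gamma'^2\,\frac{\tau_{m'}(F;v^2)}{\tau_{m'-1}(F;v^2)}\le1 .
\]
The product of the two ratios is $S(u^2)S(v^2)$, $T(u^2)F(v^2)$ or $F(u^2)T(v^2)$. In each case it is at least $\kappa_1^2$. Hence $|\gamma\gamma'|\kappa\le\kappa/\kappa_1<1$, a contradiction.

\smallskip\noindent
{\it Step 4: approximation.} Fix $\epsilon$ small enough for Steps 2 and 3. For $f\in C^6[-1,1]$ and distinct $u_1,\dots,u_4\in(-1,1)$, the matrix $(f(u_iu_j))$ is congruent to the matrix of divided differences
\[
\big([u_1,\dots,u_i]_u\,[u_1,\dots,u_j]_v\,f(uv)\big)_{1\le i,j\le4},
\]
whose entries are bounded by a constant times $\|f\|_{C^6}$. For $f_0:=1+x+x^2+x^3$, the latter matrix is $VV^T$, with $V$ unitriangular and bounded. It is thus positive definite uniformly in the $u_i$. So for each $\delta>0$, every polynomial $p$ sufficiently close to $f_\epsilon+\delta f_0$ in $C^6[-1,1]$ satisfies $p[uu^T]\succeq0$, first for distinct $u_i$ and then, by continuity, for all. If $\delta$ and the approximation error are small, $p[A]$ still has a negative eigenvalue for the matrix $A$ of Step 2.
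\end{pf}

\end{document}
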